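# Seshadri constants of K3 surfaces of every degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a very general polarized K3 surface of any degree $d$ has Seshadri constant $\sqrt d$ at a very general point. We also compute the global Seshadri constant in degrees 14 and 24 outside finitely many explicit Noether–Lefschetz divisors. These are the two further degrees singled out by Galati and Knutsen.

## 1. Introduction

We work over $\mathbb C$. For an ample line bundle $L$ on a smooth projective surface $X$, put
$$\varepsilon(L;x)=\inf_{C\ni x}\frac{L\cdot C}{\operatorname{mult}_xC},\qquad \varepsilon(L)=\inf_{x\in X}\varepsilon(L;x).$$
One always has $\varepsilon(L;x)\le\sqrt{L^2}$. A *polarized K3 surface of degree $d$* is a K3 surface with a primitive ample $L$ such that $L^2=d$.

**Previous results.**

* Bauer [Ba] computed $\varepsilon(L)$ for quartics.
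* Knutsen [Kn] proved $\varepsilon(L)=\sqrt d$ when $\operatorname{Pic}X=\mathbb ZL$ and $d$ is a square. He gave lower bounds close to $\lfloor\sqrt d\rfloor$ in the other degrees.
* Galati and Knutsen [GK] computed $\varepsilon(L)$ for $d=6,8$. The general values are $2$ and $8/3$. They observed that their approach could at best also reach $d=14,24$, and left these degrees open.
* The first irrational Seshadri constants were found in 2026, on rational surfaces, by Laface and Ugaglia [LU] and by Malara, Merta, Szpond and Zieliński [MMSZ].
* Building on OpenAI's proof of Nagata's conjecture [O1], Rollenske [Rol, Theorem C] proved $\varepsilon(L;x)=\sqrt2$ at a very general point of a very general K3 surface of degree 2.

To my knowledge, the value at a very general point was not known in any non-square degree $d>2$, not even for $d=6,8$. We determine it in all degrees.

**Theorem A.** *Let $d\geq2$ be even and let $(X,L)$ be a very general polarized K3 surface of degree $d$. Then $\varepsilon(L;x)=\sqrt d$ for very general $x\in X$. In particular, this constant is irrational unless $d$ is a square.*

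We prove this for all $d\ge4$, without using Nagata's conjecture or its proof. The case $d=2$ is Rollenske's theorem.

**Theorem B.** *Let $(X,L)$ be any polarized K3 surface of degree $14$ (resp. $24$).*

1. *We have $\varepsilon(L)\le 7/2$ (resp. $\varepsilon(L)\le 24/5$). Equality holds unless some divisor $D$ satisfies $0<(L\cdot D)^2-L^2D^2<56$ (resp. $<198$). In particular, equality holds if $X$ has Picard rank one.*
2. *If $L^2=14$ and $\varepsilon(L)<7/2$, then $\varepsilon(L)$ is computed by an irreducible curve $C$ with a point of multiplicity $m$, where $(C^2,L\cdot C,m)$ is one of*
$$(-2,e,1)\ \ (e\le3),\qquad(0,e,2)\ \ (e\le 6),\qquad(2,6,2),\qquad(4,10,3).$$

So in degrees $6,8,14,24$ we know both the minimum and the maximum of $x\mapsto\varepsilon(L;x)$ on a very general surface. We do not determine the minimum in the other non-square degrees $d>2$.

**Corollary C.**

1. *On a very general polarized K3 surface of degree $d$, the multipoint Seshadri constant at $r\ge9$ very general points is $\sqrt{d/r}$.*
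2. *Let $Y$ be the blow-up of $\mathbb P^2$ at nine very general points, let $E$ be one of the exceptional curves, and let $k\ge2$. Then $-kK_Y+E$ is ample, and its Seshadri constant at a very general point is $\sqrt{2k-1}$.*

Part 1 was known for $r\gg0$ [O2], with a threshold growing with $d$ [Br], and for quartics [Ca]. Part 2 gives infinitely many irrational Seshadri constants on a surface of fixed Picard number, as asked for in [MMSZ].

**Method and credit.** We degenerate the K3 surface to a union of two rational surfaces, one of which carries all the volume. On that component we move the point onto the middle curve of an $A_3$-chain. This reflects the Seshadri class into a class orthogonal to the canonical class (§3). The main work is to prove that the reflected class is nonnegative on the relevant curves of the special surface (§§4–5).

The strategy of combining a reflection with a dynamically constructed nef class comes from [LU, MMSZ], who build on work of Petrakiev and of Dionne and Roth. Lemma 3.1 is an orbifold version of their reflection in a $(-4)$-curve. The Hodge index argument in Lemma 5.1 follows de Fernex [dF]. Section 2 uses the genus bound as in [Kn, GK].

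## 2. Proof of Theorem B

Let $(d,r)=(14,4)$ or $(24,5)$. The bundle $J$ of $(r-1)$-jets of $L$ has rank $N=r(r+1)/2$, and $h^0(L)=d/2+2=N-1$. It is filtered with quotients $\operatorname{Sym}^k\Omega_X\otimes L$ for $0\le k<r$. Hence
$$c_2(J)=\binom N2d+24\sum_{k<r}\binom{k+2}3>0 .$$
If $H^0(L)\otimes\mathcal O_X\to J$ were injective on every fibre, its cokernel would be a line bundle and $c_2(J)$ would vanish. So some member of $|L|$ has a point of multiplicity at least $r$, and $\varepsilon(L)\le d/r$.

Now let $C$ be an irreducible curve of degree $e=L\cdot C$ with a point of multiplicity $m$, and suppose $e/m<d/r$. Adjunction and the Hodge index theorem give
$$d(m^2-m-2)\le d\,C^2\le e^2<d^2m^2/r^2. \tag{1}$$
If $C\sim nL$, then $m\ge rn+1$, so $rn(rn+1)-2\le dn^2$. This is false for every $n\ge1$. Therefore $C$ is not proportional to $L$, and
$$0<e^2-dC^2<d\bigl(m+2-(1-d/r^2)m^2\bigr).$$
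The right side is at most $56$ (resp. $198$). This proves part 1.

Let $d=14$. Then (1) forces $m\le9$, so if $\varepsilon(L)<7/2$, some such $C$ computes $\varepsilon(L)$. We use two standard facts about a class $D$ with $L\cdot D>0$ (see [GK, §3]):

* If $D^2\ge-2$, then $D$ is effective, so $\varepsilon(L)\le L\cdot D$.
* If $D^2\ge0$, then $|D|$ has a singular member, so $\varepsilon(L)\le L\cdot D/2$.

For $m\le2$, these facts and (1) give the first three cases of part 2. The table lists all solutions of (1) with $m\ge3$ other than $(C^2,e,m)=(4,10,3)$.

| $(m,e)$ | $D$ | $L\cdot D$ | $D^2$ | bound for $\varepsilon(L)$ |
|---|---|---|---|---|
| $(3,8)$ | $2C-L$ | $2$ | $-2$ | $2$ |
| $(3,9)$ | $L-C$ | $5$ | $0$ | $5/2$ |
| $(3,10)$ with $C^2=6$ | $L-C$ | $4$ | $0$ | $2$ |
| $(4,12),(4,13)$ | $L-C$ | $\le2$ | $\ge-2$ | $2$ |
| $(5,16),(5,17)$ | $C-L$ | $\le3$ | $\ge-2$ | $3$ |
| $(6,20)$ | $C-L$ | $6$ | $2$ | $3$ |
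| $(7,24)$ | $2L-C$ | $4$ | $0$ | $2$ |

In each row the bound is smaller than $e/m$, a contradiction. ∎

## 3. $A_3$-chains

An *$A_3$-chain* is a chain $N_1,G,N_2$ of smooth rational $(-2)$-curves with $G$ in the middle. Put $\widehat G=G+\frac12(N_1+N_2)$. Then $\widehat G\cdot N_i=0$ and $\widehat G^2=-1$.

From now on a *family* is a proper smooth holomorphic family of surfaces over a disc $\Delta$ with coordinate $\eta$. We shrink $\Delta$ freely.

### The flop

We recall Brieskorn's simultaneous resolution; see [BW] and [KM]. Suppose the central fibre of a family $\mathcal Y$ contains an $A_3$-chain, and that $N_1,N_2$ extend to families $\mathcal N_1,\mathcal N_2$ of $(-2)$-curves. Near the chain, $\mathcal Y$ is a crepant simultaneous resolution of
$$pq=(t-t_1(\eta))^2\,(t-t_2(\eta))^2,\qquad t_1(0)=t_2(0)=0. \tag{2}$$
The divisor $\mathcal N_i$ is contracted to the section $\nu_i=\{p=q=0,\ t=t_i\}$. The function
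$$z=p/(t-t_2)^2=(t-t_1)^2/q$$
is a morphism to $\mathbb P^1$. It restricts to a coordinate on $G$, and it equals $0$ on $N_1$ and $\infty$ on $N_2$.

Assume $t_1\not\equiv t_2$. Exchanging $t_1$ and $t_2$ gives a second simultaneous resolution $\mathcal Y'$, the *flop*, with the following properties.

* It has the same central fibre as $\mathcal Y$, and it is isomorphic to $\mathcal Y$ over $\eta\ne0$.
* Its coordinate is $z'=p/(t-t_1)^2$.
* The curves over $\nu_1$ now specialize to $N_2$, and those over $\nu_2$ to $N_1$.
* The two specialization maps on $H^2$ differ by the Weyl group element $(13)(24)$. On classes orthogonal to $N_1$ and $N_2$, this is the reflection $\gamma\mapsto\gamma+2(\gamma\cdot\widehat G)\widehat G$.

### Moving a multiple point onto the chain

**Lemma 3.1.** *Let $Y$ be a smooth projective surface with an $A_3$-chain $N_1,G,N_2$. Let $x\in G\setminus(N_1\cup N_2)$ and let $E$ be the exceptional curve of $\operatorname{Bl}_xY$. Let $A$ be a line bundle with $A\cdot N_i=0$ and $A\cdot G=\beta\ge0$, and let $\mu\ge\beta$ be an integer.*

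*Suppose that for every $y\in Y$ some member of $|A|$ has multiplicity at least $\mu$ at $y$. Then $2\bigl(A-(\mu-\beta)\widehat G-\beta E\bigr)$ is effective on $\operatorname{Bl}_xY$. Here $A$ and $\widehat G$ are pulled back from $Y$.*

*Proof.* Near the chain, $Y$ is the toric resolution of $pq=t^4$, and $A\cong z^*\mathcal O(\beta)$ with $z=p/t^2$. After rescaling, $(z,t)$ are local coordinates at $x=(1,0)$, and $G=\{t=0\}$.

Along the two non-compact toric curves, the monomial $z^it^k$ has orders $k+2i$ and $k-2i$. Hence every section of $A$ has an expansion $\sum_{k\ge0}t^kf_k(z)$, where $f_k$ is a Laurent polynomial with exponents in $[-k/2,\ \beta+k/2]$.

Having multiplicity at least $\mu$ at $(z,t)=(1,\eta)$ is a system of linear conditions depending holomorphically on $\eta$. By hypothesis it has a holomorphic solution $s_\eta\in H^0(A)$ with $s_0\ne0$. Let $k_0$ be the order of $s_0$ along $G$.

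Substitute $t=\eta T$ in $s_\eta$, and let $\eta^wF(z,T)$ be the term of lowest order in $\eta$. Then:

* $w\le k_0$;
* $F=\sum_{k\le w}T^kg_k(z)\neq0$, where the exponents of $g_k$ lie in $[-k/2,\ \beta+k/2]$;
* $F$ has multiplicity at least $\mu$ at $(1,1)$.

Put $P=1+\lambda(\zeta-\zeta^{-1})$ with $\lambda\in\mathbb C$ general. Then $P^wF(\zeta^2,1/P)$ is a nonzero Laurent polynomial in $\zeta$ with exponents in $[-w,\ 2\beta+w]$. It vanishes to order at least $\mu$ at both $\zeta=1$ and $\zeta=-1$. Hence $2\mu\le2\beta+2w$, and so $k_0\ge\mu-\beta$.

Since $A\cdot N_i=0$, the order of $s_0$ along $N_i$ is at least $k_0/2$. Also $\operatorname{mult}_xs_0\ge\mu$. So $\operatorname{div}(s_0)-(\mu-\beta)\widehat G$ is an effective half-integral divisor with multiplicity at least $\beta$ at $x$. ∎

## 4. A family of rational surfaces

### The central fibre

Let $C_0,N_1,R,N_2$ be the four toric boundary curves of $\mathbb P^1\times\mathbb P^1$, in cyclic order. Choose two points on each of them, and a ninth point $x\in C_0$. We require that the nine toric coordinates of these points be algebraically independent over $\mathbb Q$.

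Let $Y_0$ be the blow-up at the first eight points, and keep the names of the four curves. They form an anticanonical cycle of $(-2)$-curves.

Let $S_0=\operatorname{Bl}_xY_0$, and let $C$ be the strict transform of $C_0$. Put $K=K_{S_0}$. Then
$$K^2=-1,\qquad C^2=-3,\qquad D=C+N_1+R+N_2\in|-K|.$$
The components of $D$ span a negative definite lattice. Let $\Lambda\subset\operatorname{Pic}S_0$ be its orthogonal complement. We call a real class *forward* if it lies in the closure of the positive cone.

Let $E_0$ be the exceptional curve over $x$, and let $E_1,E_2$ be those over the other two points of $C_0$. Put
$$f_i=E_i-K,\qquad \Lambda_0=\langle f_0,f_1,f_2\rangle\subset\Lambda,\qquad \omega=\widehat R,\qquad M=\Lambda_0\oplus\mathbb Z\omega .$$
Then $f_i^2=0$, $f_i\cdot f_j=1$ for $i\ne j$, $\omega^2=-1$ and $\omega\perp\Lambda$. The pull-back of $-K_{Y_0}$ is $f_0$, and the pull-back of $\widehat{C_0}$ is $f_0-\omega$.

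### Periods

Put $n_i=C\cap N_i$. Let $\mathcal L$ be a line bundle on $D$ of degree zero on each component. Its trivialization along $N_1+R+N_2$ identifies its fibres at $n_1$ and $n_2$. Define
$$\chi(\mathcal L)=\sigma(n_1)/\sigma(n_2)\in\mathbb C^*,\qquad\text{where } 0\ne\sigma\in H^0(C,\mathcal L|_C).$$
This is the usual isomorphism $\operatorname{Pic}^0D\cong\mathbb C^*$. Let $z$ be a coordinate on $C$ with $z(n_1)=0$ and $z(n_2)=\infty$. For $y,y'\in C\setminus\{n_1,n_2\}$, the section $(z-z(y'))/(z-z(y))$ shows that
$$\chi(\mathcal O_D(y-y'))=z(y')/z(y). \tag{3}$$

Restriction to $D$ gives a character $\chi_0:\Lambda\to\mathbb C^*$. Up to sign, $\chi_0(\gamma)$ is a monomial in the nine coordinates, whose exponents are, up to sign, the nine multiplicities of $\gamma$. These multiplicities determine $\gamma\in\Lambda$. Hence the values of $\chi_0$ on a basis of $\Lambda$ are algebraically independent over $\mathbb Q$. Let $\mathbb F\subset\mathbb C$ be the rational function field they generate.

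### The family

Let $V$ be obtained like $Y_0$, but without blowing up one of the two points on $R$. Call this point $o$. Then $V$ is a weak del Pezzo surface of degree one.

Its anticanonical pencil is spanned by the equation $s_0$ of the cycle and the equation $s_1$ of a smooth member. The section $s_1$ has no zero on the chain $N_1,C_0,N_2$. Since $\chi_0(f_0)\ne1$, we have $h^0(-K_{Y_0})=1$, so $o$ is not the base point of the pencil.

Choose a holomorphic arc $o(\eta)$ with $o(0)=o$ and $(s_0/s_1)(o(\eta))=\eta$. Put
$$Y_\eta=\operatorname{Bl}_{o(\eta)}V,\qquad S_\eta=\operatorname{Bl}_xY_\eta .$$
Every $Y_\eta$ contains the chain $N_1,C_0,N_2$, and $x\in C_0$. For small $\eta\ne0$, the section $s_0-\eta s_1$ defines a smooth anticanonical curve on $Y_\eta$.

In a family of rational surfaces we identify the Picard groups of all fibres. A class is *persistent* if it is effective on the fibres over all small $\eta\ne0$. A real class $\xi$ is *good* if $\xi\cdot\gamma\ge0$ for every persistent $\gamma$. Good classes form a closed cone. By semicontinuity, a class that is nef on the central fibre is good.

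**Proposition 4.1.** *In the family $(S_\eta)$, every forward class $\xi\in M_{\mathbb R}$ with $\xi^2=0$ and $\xi\cdot\omega\le0$ is good.*

We prove this in §5. First we record the consequence we need.

**Proposition 4.2.** *Let $L=-kK_{Y_\eta}+b_1E_1+b_2E_2$ be an integral class with $b=b_1+b_2>0$ and $d=L^2\ge b^2$. Let $n,\mu$ be positive integers with $\mu>n\sqrt d$. Then there are arbitrarily small $\eta\ne0$ such that, for general $y\in Y_\eta$, no member of $|nL|$ has multiplicity at least $\mu$ at $y$.*

*Proof.* Suppose not. By semicontinuity, for all small $\eta\neq0$ such a member exists at every $y\in Y_\eta$. We have $L\cdot N_i=0$ and $L\cdot C_0=b$. By Lemma 3.1 the class $2\gamma$ is persistent, where
$$\gamma=nL-(\mu-nb)(f_0-\omega)-nbE_0 .$$
Put $m=\sqrt d$ and
$$\xi=L-(m-b)(f_0-\omega)-bE_0 .$$
Since $L-bE_0=(k-b)f_0+b_1f_1+b_2f_2$, we have $\xi\in M_{\mathbb R}$. Using $L\cdot(f_0-\omega)=b$ and $(f_0-\omega)^2=-1$, we find
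$$\xi^2=0,\qquad \xi\cdot f_0=b>0,\qquad \xi\cdot\omega=b-m\le0,\qquad \xi\cdot\gamma=m(nm-\mu)<0 .$$
This contradicts Proposition 4.1. ∎

## 5. Proof of Proposition 4.1

We change the central fibre by flops until a given integral class becomes nef on it. The difficulty is to show that the next flop is always available. We control this with three first-order invariants of the family.

### Models

A *model* is a family $\mathcal S\to\Delta$ of rational surfaces with the following data and properties.

* The central fibre $S$ carries an anticanonical cycle $D=C+N_1+R+N_2$ of smooth rational curves, and it contains a $(-1)$-curve meeting $C$.
* An isometry $\operatorname{Pic}S\cong\operatorname{Pic}S_0$ is given. It preserves the classes of the four components and the forward cone.
* The curves $N_1,N_2$ extend to families $\mathcal N_1,\mathcal N_2$ of $(-2)$-curves.
* The period character $\chi:\Lambda\to\mathbb C^*$ of $(S,D)$ satisfies $\chi(\gamma)/\chi_0(\gamma)\in(\mathbb F^*)^2$ for all $\gamma\in\Lambda$.

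The family $(S_\eta)$ is a model, which we call the *initial model*.

In every model, $\chi$ is injective. Otherwise some primitive $\gamma$ would have $\chi(\gamma)$ equal to a root of unity in $\mathbb F$, hence to $\pm1$. Then $\pm\chi_0(\gamma)$ would be a square in $\mathbb F$. This is impossible, because it is a monomial with an odd exponent.

**Lemma 5.1.** *Let $S$ be the central fibre of a model.*

1. *Every forward class in $\Lambda_{\mathbb R}$ is nef on $S$.*
2. *If $f\in\Lambda$ is primitive, isotropic and forward, then $f+K$ is the class of a $(-1)$-curve meeting $C$.*

*Proof.* Let $\Gamma\not\subset D$ be an irreducible curve, and put $\kappa=K\cdot\Gamma\le0$. If $\kappa=0$, then $\Gamma$ is disjoint from $D$, so it lies in $\ker\chi=0$. This is absurd, so $\kappa\le-1$.

The projection of $\Gamma$ to $K^\perp$ is $\Gamma'=\Gamma+\kappa K$. By adjunction,
$$\Gamma'^2=2p_a(\Gamma)+(\kappa+1)(\kappa-2)\ge0,$$
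with equality only if $\Gamma$ is a $(-1)$-curve.

We claim that $\Gamma'$ is forward. Let $E$ be a $(-1)$-curve meeting $C$. Contracting $E$ turns $D$ into a cycle of $(-2)$-curves, which is nef. Its pull-back is $g=E-K$, so $\Gamma'\cdot g=\Gamma\cdot g\ge0$. If this is positive, the claim follows.

If it is zero, then $\Gamma'=jg$ for some $j$ by the Hodge index theorem. So $\Gamma=(j+\kappa)g-\kappa E$. Pushing forward along the contraction of $E$ gives $j+\kappa\ge0$, so $j>0$. This proves the claim.

For forward $\lambda\in\Lambda_{\mathbb R}$ we get $\lambda\cdot\Gamma=\lambda\cdot\Gamma'\ge0$. Also $\lambda$ is zero on the components of $D$. This proves part 1.

For part 2, the class $f+K$ is effective by Riemann–Roch. Write it as $Z+\Gamma_1+\dots+\Gamma_n$, where $Z$ is supported on $D$ and each $\Gamma_i\not\subset D$ is irreducible. As $f$ is nef and $f\cdot(f+K)=0$, we have $f\cdot\Gamma_i'=0$. Hence $\Gamma_i'=j_if$ with integers $j_i\ge0$, and $\Gamma_i=j_if+K$ is a $(-1)$-curve. Since $K$ is not effective, $j_i\ge1$.

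Projecting to $\Lambda_{\mathbb R}$ gives $\sum j_i=1$. So $n=1$ and $f+K=\Gamma_1$. Finally, $(f+K)\cdot C=1$. ∎

### First-order invariants

Fix a model and a section $s\in H^0(S,-K)$ with divisor $D$. Let $\mathbb L$ be the one-dimensional space $H^0(N_1+R+N_2,\,-K)$. We identify it with $H^0(N_i,-K)$ and with the fibre of $-K$ at $n_i$, for $i=1,2$.

Let $E\subset S$ be a $(-1)$-curve meeting $C$. It deforms to a divisor $\mathcal E$. Contracting $\mathcal E$ exhibits $\mathcal S$ as the blow-up of a family $\mathcal Y$ along a section $x(\eta)$. Let $Y$ be the central fibre of $\mathcal Y$, and identify $D$ with its image in $Y$. Put
$$f=E-K,\qquad u=\chi(f)\neq1 .$$
Since $u\ne1$, we have $h^0(-K_Y)=1$, and so $h^1(-K_Y)=0$. Therefore $s$ extends to a section $\tilde s$ of $-K_{\mathcal Y/\Delta}$, unique up to a factor $1+O(\eta)$.

The restrictions of $\tilde s$ to $\mathcal N_i$ and to the section $x(\eta)$ vanish at $\eta=0$. We take their first derivatives:

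* Let $\tau_i\in\mathbb L$ be the value of $\eta^{-1}\tilde s|_{\mathcal N_i}$ at $\eta=0$.
* Let $\psi$ be the section of the trivial bundle $-K_Y|_C$ whose value at $x(0)$ is $\lim_{\eta\to0}\eta^{-1}\tilde s(x(\eta))$.

Then $\psi(n_1)=u\,\psi(n_2)$ in $\mathbb L$. Define
$$a=\psi(n_2)-\psi(n_1),\qquad c_i=\psi(n_i)-\tau_i\quad(i=1,2).$$
Note that $c_2-c_1-a=\tau_1-\tau_2$.

**Lemma 5.2.** *The elements $a,c_1,c_2\in\mathbb L$ do not depend on $E$.*

*Proof.* View $\tilde s$ as a meromorphic section $s_E$ of $-K_{\mathcal S/\Delta}$. It has at most a simple pole along $\mathcal E$, and it restricts to $s$ on $S$.

Let $E'$ be a second such curve, and use primes for its data. The points $E\cap C$ and $E'\cap C$ are distinct, because $\chi(E-E')\ne1$. Put
$$\varphi=\bigl(\eta^{-1}(s_E-s_{E'})\bigr)\big|_S\ \in H^0(S,-K+E+E').$$
Its restriction to $N_1+R+N_2$ is an element $\varphi_0\in\mathbb L$. Restricting to $\mathcal N_i$ shows that $\varphi_0=\tau_i-\tau_i'$ for $i=1,2$.

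Near $E\cap C$ the section $s_{E'}$ is holomorphic, so as a section of $-K_{\mathcal S/\Delta}+\mathcal E$ it vanishes on $\mathcal E$. Restricting to $\mathcal E$ therefore shows that $\varphi|_C$ has the same polar part at $E\cap C$ as $\psi$. Likewise it has the same polar part at $E'\cap C$ as $-\psi'$.

So $\varphi|_C-\psi+\psi'$ is a holomorphic section of $-K|_C\cong\mathcal O(-1)$, and it vanishes. Evaluating at $n_i$ gives
$$\psi(n_i)-\psi'(n_i)=\varphi_0=\tau_i-\tau'_i\qquad(i=1,2).$$
The lemma follows. ∎

Call a model *admissible* if $a\ne0$ and $c_1/a,\,c_2/a\in\mathbb F$. We then identify $\mathbb L$ with $\mathbb C$ so that $a=1$.

In the initial model, take $E=E_0$ and $\tilde s=s_0-\eta s_1$. Then $\psi,\tau_1,\tau_2$ are all restrictions of $-s_1$, and $a=(1-u)\psi(n_2)\ne0$. So the initial model is admissible, with
$$(c_1,c_2)=(0,0).$$

When $c_1c_2\ne0$, we extend $\chi$ to $\Lambda\oplus\mathbb Z\omega$ by setting $\chi(\omega)=c_1/c_2$. For a class $r$ with $r^2=-1$, write $\sigma_r(\gamma)=\gamma+2(\gamma\cdot r)r$.

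### Two moves

**Lemma 5.3.** *Let $\mathcal S$ be an admissible model.*

**(R)** *Suppose $c_2-c_1\ne1$. Then there is an admissible model $\mathcal S'$ with*
$$\chi'|_\Lambda=\chi|_\Lambda,\qquad(c_1',c_2')=(c_2-1,\ c_1+1).$$
*A class $\xi\in M_{\mathbb R}$ is good for $\mathcal S$ if and only if $\sigma_\omega\xi$ is good for $\mathcal S'$.*

**(C)** *Suppose $c_1c_2\ne0$. Let $f\in\Lambda_0$ be isotropic, forward and primitive in $\Lambda$. Then there is an admissible model $\mathcal S'$ with*
$$\chi'=\chi\circ\sigma_{f-\omega}\ \text{ on }\Lambda\oplus\mathbb Z\omega,\qquad c_1'c_2'=c_1c_2 .$$
*A class $\xi\in M_{\mathbb R}$ is good for $\mathcal S$ if and only if $\sigma_{f-\omega}\xi$ is good for $\mathcal S'$.*

*Proof.* In both cases $\mathcal S'$ will be isomorphic to $\mathcal S$ over $\eta\neq0$. The statements about good classes then follow from the action of the flop on $H^2$.

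The resolutions of (2) are crepant. So $\tilde s$ descends to the singular family and is unchanged by a flop, and $\tau_i$ is its derivative along $\nu_i$.

**(R)** Consider the chain $N_1,R,N_2$ in $\mathcal S$. We have $\tau_1-\tau_2=c_2-c_1-1\ne0$. So $\nu_1\ne\nu_2$, and the flop $\mathcal S'$ of this chain exists.

It has the same central fibre as $\mathcal S$, and the flop commutes with the contraction of $\mathcal E$. Hence $\chi|_\Lambda$ and $\psi$ are unchanged, while $\tau_1$ and $\tau_2$ are exchanged. This gives
$$a'=a,\qquad c_1'=\psi(n_1)-\tau_2=c_2-a,\qquad c_2'=\psi(n_2)-\tau_1=c_1+a .$$

**(C)** By Lemma 5.1, $E=f+K$ is a $(-1)$-curve meeting $C$. Contract $\mathcal E$ to obtain $\mathcal Y$ and the section $x(\eta)$. In $Y$, the curves $N_1,C,N_2$ form an $A_3$-chain. We use the local model (2) for this chain.

Identify $H^0(N_1+C+N_2,-K_Y)$ with $\mathbb L$ by restriction to $N_2$. Restriction to $N_1$ then becomes multiplication by $u=\chi(f)$. In this space, let $\ell,\ell_1,\ell_2$ be the derivatives of $\tilde s$ along $x(\eta),\nu_1,\nu_2$. By definition,
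$$a=(1-u)\ell,\qquad c_1=u(\ell-\ell_1),\qquad c_2=\ell-\ell_2. \tag{4}$$

If $\nu_1=\nu_2$, the flop does nothing. We exclude this case at the end of the proof under the extra condition
$$c_1\ne u\,c_2, \tag{5}$$
which says that $\ell_1\ne\ell_2$. **Condition (5) is part of the hypotheses of move (C).** It says $\chi(f-\omega)\neq1$, and we verify it below at every use of the move.

Along $x(\eta)$, the function $z$ is a unit and $t=O(\eta)$. So $p$ and $q$ are $O(\eta^2)$ there. Write $\tilde s$ in a local frame as a holomorphic function $\Phi(p,q,t,\eta)$. Then
$$\ell-\ell_i=\Phi_t(0)\cdot\frac{d}{d\eta}\Big|_{\eta=0}\bigl(t(x(\eta))-t_i(\eta)\bigr).$$
Both left sides are nonzero, because $c_1c_2\ne0$.

By (5), $\nu_1\neq\nu_2$, so the flop $\mathcal Y'$ exists. Let $x'(\eta)$ be the transformed section. Since $z'/z=(t-t_2)^2/(t-t_1)^2$, we obtain
$$\frac{z'(x'(0))}{z(x(0))}=\Bigl(\frac{\ell-\ell_2}{\ell-\ell_1}\Bigr)^2=\Bigl(\frac{uc_2}{c_1}\Bigr)^2\in(\mathbb F^*)^2 .$$
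In particular, $x'(0)\in C\setminus\{n_1,n_2\}$.

Let $\mathcal S'$ be the blow-up of $\mathcal Y'$ along $x'(\eta)$. Identify the Picard groups of both central fibres with $\operatorname{Pic}Y\oplus\mathbb ZE$. For $\gamma\in\Lambda$ we have $\gamma\cdot E=\gamma\cdot f$, so (3) gives
$$\chi'(\gamma)=\chi(\gamma)\,(uc_2/c_1)^{2\gamma\cdot f}=\chi(\sigma_{f-\omega}\gamma).$$
Thus $\mathcal S'$ is a model.

The flop fixes $u$ and $\ell$, and it exchanges $\ell_1$ and $\ell_2$. By (4),
$$a'=a,\qquad (c_1',c_2')=(uc_2,\ c_1/u).$$
So $\mathcal S'$ is admissible and $c_1'c_2'=c_1c_2$. Finally, $\chi'(\omega)=u^2c_2/c_1=\chi(2f-\omega)=\chi(\sigma_{f-\omega}\omega)$. ∎

### Two lattice lemmas

Call $f\in\Lambda_0$ a *cusp* if it is isotropic, forward and primitive in $\Lambda$.

**Lemma 5.4.** *Let $\xi\in M$ be forward and isotropic, with $\xi\cdot\omega>0$. Then there is a cusp $f$ with $0<\xi\cdot f<\xi\cdot\omega$. For this cusp, $\xi\cdot(f-\omega)<0$ and $|\sigma_{f-\omega}\xi\cdot\omega|<\xi\cdot\omega$.*

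*Proof.* Put $\theta=\xi\cdot\omega$ and $\rho=f_2-f_0-f_1$. Then $\rho^2=-2$ and $\rho\perp f_0,f_1$. Write $\xi=\alpha f_0+\beta f_1+\lambda\rho-\theta\omega$, so that $\alpha\beta-\lambda^2=\theta^2/2$.

For coprime integers $i,j$, the class $f=i^2f_0+j^2f_1+ij\rho$ is a cusp, and
$$\xi\cdot f=\beta i^2-2\lambda ij+\alpha j^2 .$$
This binary form is positive definite of determinant $\theta^2/2$. By Hermite's bound it takes a value in $(0,\sqrt{2/3}\,\theta]$ at a primitive vector. The last assertion follows from $\sigma_{f-\omega}\xi\cdot\omega=2\,\xi\cdot f-\theta$. ∎

**Lemma 5.5.** *Let $g_1,\dots,g_k$ be cusps, $k\ge1$. Put $r_j=g_j-\omega$ and $w_j=\sigma_{r_1}\cdots\sigma_{r_j}$, with $w_0=1$. Suppose some $\xi$ satisfies $\xi\cdot w_{j-1}r_j<0$ for all $j$. Then, for $1\le j\le k$, the classes $\omega+w_{j-1}r_j$ and $\omega+w_j\omega$ are nonzero and forward.*

*Proof.* Distinct cusps $g,g'$ satisfy $(g-\omega)\cdot(g'-\omega)=g\cdot g'-1\ge0$. So for the form $-2(\ \cdot\ )$, the distinct $r_j$ have as Gram matrix a symmetric generalized Cartan matrix. Every real root of the associated root system is a nonnegative or a nonpositive integral combination of simple roots.

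Put $\beta_j=w_{j-1}r_j$. Suppose $\beta_j$ is the first negative root among them. The exchange condition [Ka, Lemma 3.10] then gives $\beta_j=-\beta_i$ for some $i<j$. This is impossible, since $\xi$ is negative on both. So each $\beta_j$ is a nonnegative integral combination $\sum n_ir_i$, with $n=\sum n_i\ge1$.

Since $\omega\cdot r_i=1$, we get $(\omega+\beta_j)^2=2n-2\ge0$. The component of $\omega+\beta_j$ in $\Lambda_0$ is $\sum n_ig_i$, which is nonzero and forward. So $\omega+\beta_j$ is nonzero and forward.

Next, $w_j\omega=\omega+2(\beta_1+\dots+\beta_j)$. Hence $\omega\cdot w_j\omega\ge1$ and $(\omega+w_j\omega)^2\ge0$. The component in $\Lambda_0$ is again nonzero and forward, and we conclude in the same way. ∎

### The algorithm

Rational rays are dense in the isotropic cone of $M_{\mathbb R}$. So it suffices to prove Proposition 4.1 for $\xi\in M$. Starting from the initial model, we proceed as follows.

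* If $\xi\cdot\omega=0$, stop.
* If $\xi\cdot\omega<0$, apply move (R) and replace $\xi$ by $\sigma_\omega\xi$.
* If $\xi\cdot\omega>0$, apply move (C) with a cusp $f$ from Lemma 5.4, and replace $\xi$ by $\sigma_{f-\omega}\xi$.

Move (R) changes the sign of the integer $\xi\cdot\omega$, and move (C) lowers its absolute value. So the procedure stops. At the end, $\xi$ is a forward class in $\Lambda_0$. It is nef on the central fibre by Lemma 5.1, hence good. By Lemma 5.3, the original class is good for the initial model.

It remains to check the hypotheses of each move, including (5).

Put $h_0=f_0+f_1$, so $h_0^2=2$. Let $v$ be the monomial valuation of $\mathbb F$ with $v(\chi_0(\gamma))=h_0\cdot\gamma$. For an admissible model with $c_1c_2\ne0$, define $h\in M_{\mathbb R}$ by
$$h\cdot\gamma=v(\chi(\gamma))\qquad(\gamma\in M).$$
In particular, $h\cdot\omega=v(c_1)-v(c_2)$. We prove by induction that the following holds after each move (R):
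$$c_1c_2\ne0,\qquad v(c_1)\le0,\qquad v(c_2)=0,\qquad h\text{ is forward with }h^2>0. \tag{$*$}$$

The first move is of type (R). It is allowed because $(c_1,c_2)=(0,0)$. It gives $(c_1,c_2)=(-1,1)$ and $h=h_0$, so $(*)$ holds.

Assume $(*)$, and put $e=-v(c_1)=-h\cdot\omega\ge0$. Let $\xi$ be the current class. Let $g_1,\dots,g_k$ be the cusps in the following run of moves (C), and use the notation of Lemma 5.5. The hypothesis of that lemma holds by Lemma 5.4. Since $h$ lies in the open forward cone, we get
$$h\cdot w_{j-1}r_j>e\ge0,\qquad h\cdot w_k\omega>e. \tag{6}$$

*The moves (C) are allowed.* The product $c_1c_2$ is constant along the run, so it stays nonzero. Before the $j$-th move the character is $\chi\circ w_{j-1}$. By (6), its value on $r_j$ has positive valuation, so this value is not $1$. This is condition (5).

*The next move (R), if there is one, is allowed.* Let $\bar c_1,\bar c_2,\bar h$ be the data after the run. Then $\bar h=w_k^{-1}h$ is forward with positive square, and
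$$v(\bar c_1)+v(\bar c_2)=-e,\qquad v(\bar c_1)-v(\bar c_2)=h\cdot w_k\omega>e .$$
Hence $v(\bar c_1)>0>v(\bar c_2)$. In particular, $\bar c_2-\bar c_1\ne1$.

*Property $(*)$ is restored.* After this move we have
$$v(c_1')=v(\bar c_2-1)=v(\bar c_2)<0,\qquad v(c_2')=v(\bar c_1+1)=0 .$$
The new vector $h'$ has the same component in $(\Lambda_0)_{\mathbb R}$ as $\bar h$, and
$$|h'\cdot\omega|=-v(\bar c_2)<v(\bar c_1)-v(\bar c_2)=|\bar h\cdot\omega| .$$
So $h'$ is forward with positive square.

This completes the induction and the proof of Proposition 4.1. ∎

## 6. Proof of Theorem A and Corollary C

Let $d\ge4$ be even, and fix positive integers $n,\mu$ with $\mu>n\sqrt d$. On the surfaces $Y=Y_\eta$, consider
$$L_Y=\begin{cases}-kK_Y+E_1+E_2&\text{if }d=4k-2,\\ -kK_Y+2E_1&\text{if }d=4k-4.\end{cases}$$
Then $L_Y^2=d$ and $-K_Y\cdot L_Y=2$.

Proposition 4.2 applies with $b=2$. So we can choose $Y$, a smooth curve $\delta\in|-K_Y|$ and a point $y\in Y\setminus\delta$ such that no member of $|nL_Y|$ has multiplicity at least $\mu$ at $y$.

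**Step 1: a degenerate K3 surface.** Put $A=L_Y|_\delta$, and choose another line bundle $A'\not\cong A$ of degree two on $\delta$. The pencils $|A|$ and $|A'|$ embed $\delta$ in $\mathbb P^1\times\mathbb P^1$ as a curve of bidegree $(2,2)$. Let $H,H'$ be the two ruling classes, with $H|_\delta=A$.

Let $Y'$ be the blow-up of $\mathbb P^1\times\mathbb P^1$ at eight distinct points of $\delta$ whose sum lies in $|A^2\otimes A'^2\otimes N_{\delta/Y}|$. Then $N_{\delta/Y'}\cong N_{\delta/Y}^{-1}$. So
$$X_0=Y\cup_\delta Y'$$
is a d-semistable K3 surface in the sense of Friedman.

The bundles $L_Y$ and $H$ glue to a line bundle $L_0$ on $X_0$, with Euler characteristic
$$(d/2+2)+2-2=d/2+2 .$$

A section of $L_0^n$ that vanishes on $Y$ gives a section of $nH-\delta$ on $Y'$. This is zero, because $H$ is nef and $H\cdot(nH-\delta)=-2$. Therefore
$$H^0(X_0,L_0^n\otimes\mathfrak m_y^\mu)=0. \tag{7}$$
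Also $H^0(X_0,L_0^{-1})=0$, since neither $-L_Y$ nor $-H$ is effective.

**Step 2: smoothing with the line bundle.** By [Fr, Theorem 5.10], the Kuranishi space of $X_0$ has a smooth 20-dimensional component $B$ with the following property. The locally trivial d-semistable deformations form a smooth divisor $B_0\subset B$, and the fibres over $B\setminus B_0$ are smooth K3 surfaces.

All fibres have $h^1(\mathcal O)=0$ and $h^2(\mathcal O)=1$. So the image of $c_1(L_0)$ in $R^2\pi_*\mathcal O$ is given by one holomorphic function on $B$, where $\pi$ is the Kuranishi family. Let $Z\ni0$ be its zero set. By the exponential sequence, $L_0$ extends over any small disc mapping to $Z$.

We claim that $Z\not\subset B_0$. Otherwise $Z=B_0$ as germs, because $Z$ has codimension at most one. But we can vary $A$ in $\operatorname{Pic}^2\delta$, keeping $Y$ fixed and adjusting the eight points. This gives deformations in $B_0$ on which $L_Y$ and $H$ no longer glue, a contradiction.

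Hence $(X_0,L_0)$ deforms over a disc to smooth K3 surfaces $(X_t,L_t)$. The Euler characteristic gives $L_t^2=d$. By semicontinuity $-L_t$ is not effective, so $L_t$ lies in the positive cone.

The class $L_t$ is primitive. To see this, let $e_1,e_2$ be two of the exceptional curves of $Y'$. The class $H'-e_1-e_2$ is orthogonal to $\delta$, so it is represented by a cycle in $Y'\setminus\delta$. This cycle moves to $X_t$, and $L_t$ has degree one on it.

Finally, (7) and semicontinuity along a section through $y$ give a point $y_t\in X_t$ with
$$H^0(X_t,L_t^n\otimes\mathfrak m_{y_t}^\mu)=0 .$$

**Step 3: the very general surface.** The pair $(X_t,L_t)$ has arbitrarily small deformations of Picard rank one. On these the line bundle is ample, and the vanishing persists.

The moduli space of polarized K3 surfaces of degree $d$ is irreducible [Hu], and the vanishing is a Zariski open condition on $(X,L,x)$. So it holds for general $(X,L)$ and general $x\in X$.

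There are only countably many pairs $(n,\mu)$. Hence, for very general $(X,L)$ and very general $x$, every $C\in|nL|$ satisfies $\operatorname{mult}_xC\le n\sqrt d$, for all $n\geq1$. A very general $X$ has $\operatorname{Pic}X=\mathbb ZL$. So every curve $C$ through $x$ satisfies
$$\frac{L\cdot C}{\operatorname{mult}_xC}\ge\frac{nd}{n\sqrt d}=\sqrt d .$$
This proves Theorem A. ∎

**Proof of Corollary C.** Write $\varepsilon(L;r)$ for the Seshadri constant at $r$ very general points. Roé [Roé] proved
$$\varepsilon(L;r)\ge\varepsilon(L;1)\,\varepsilon(\mathcal O_{\mathbb P^2}(1);r).$$
The last factor equals $1/\sqrt r$, classically for $r=9$ and by [O1] for $r\ge10$. Theorem A and the volume bound now give part 1.

For part 2, put $L=-kK_Y+E$, so $L^2=2k-1$. This class is positive on $E$ and on the anticanonical cubic. Every other curve meets the cubic, because the nine points are very general, so $L$ is positive on it too. Hence $L$ is ample.

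The surfaces $Y_\eta$ are iterated blow-ups of $\mathbb P^2$ at nine points, with $E_1$ as the last exceptional curve. Such blow-ups form an irreducible family. Apply Proposition 4.2 with $(b_1,b_2)=(1,0)$, together with semicontinuity. It follows that every member of $|nL|$ has multiplicity at most $n\sqrt{L^2}$ at a very general point of $Y$. This is equivalent to $\varepsilon(L;x)=\sqrt{L^2}$; see [Rol, §2]. ∎
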